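\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=0.12\paperwidth,vmargin=0.16\paperwidth]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\vv}{\mathsf v}
\newcommand{\ww}{\mathsf w}
\newcommand{\rr}{\mathsf r}
\newcommand{\W}{\mathcal W}

\title{\Large\bfseries Bulk finite size corrections to all orders\\ for the circular ensemble with general $\beta$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For $\beta=1,2$ and $4$, Forrester and Shen showed that the $1/N^2$ correction to the bulk scaled spacing distributions of the circular $\beta$ ensemble is obtained from the limit by a second derivative. They conjectured the same for every $\beta>0$, and left open the form of the next correction, even for $\beta=2$. We prove the conjecture and extend it to all orders. For every $\beta>0$ the correlation functions, gap probabilities, spacing distributions and J\'anossy densities have complete asymptotic expansions in $1/N^2$. Each coefficient is a differential operator applied to the limit, and one sequence of operators serves for all these statistics. The operators at orders $1/N^2$ and $1/N^4$ are given explicitly. It follows that on a bounded interval the total variation distance to the ${\rm Sine}_\beta$ process is of exact order $1/N^2$. The proof combines an exact series for non-real $\beta$, a construction in the Virasoro algebra, and the maximum principle in $\beta$.
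\end{abstract}

\section{Introduction}

\subsection{Bulk scaling for the circular $\beta$ ensemble}
Write $\kappa:=\beta/2$ throughout. In the variables $x_j=N\theta_j/2\pi\in[-N/2,N/2]$, for which the density is unity, the circular $\beta$ ensemble has the probability density function (PDF)
\begin{equation}\label{pdf}
p_{\beta,N}(x_1,\dots,x_N)=\frac{\Gamma(\kappa+1)^N}{N^N\Gamma(\kappa N+1)}
\prod_{j<k}\Big|2\sin\frac{\pi(x_j-x_k)}{N}\Big|^\beta .
\end{equation}
As $N\to\infty$ the points converge in law to the ${\rm Sine}_\beta$ process \cite{KS09,VV09,VV20}. Let $E_N(k;s)$ be the probability that $(0,s)$ contains exactly $k$ points. Let $p_N(k;s)$ be the PDF of the distance between two points which have $k$ points between them. Their generating functions are
\begin{equation}\label{gen}
\mathcal E_N(s;\xi)=\sum_k(1-\xi)^kE_N(k;s),\qquad
\mathcal P_N(s;\xi)=\sum_k(1-\xi)^kp_N(k;s)=\frac1{\xi^2}\frac{d^2}{ds^2}\mathcal E_N(s;\xi).
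\end{equation}
In particular $\mathcal P_N(s;0)$ is the two-point correlation function.

For $\beta=2$ the correlations are determinants with kernel $\sin\pi(x-y)/(N\sin(\pi(x-y)/N))$. This is even in $N$, which leads to
\begin{equation}\label{exp}
\mathcal E_N(s;\xi)\sim\sum_{l\ge0}\frac{\mathcal E^{\rm bulk}_l(s;\xi)}{N^{2l}},\qquad
\mathcal P_N(s;\xi)\sim\sum_{l\ge0}\frac{\mathcal P^{\rm bulk}_l(s;\xi)}{N^{2l}}.
\end{equation}
The term $l=1$ has been used to interpret the spacings of the Riemann zeros at large height \cite{BBLM06,FM15,BFM17}. For general $\beta$ no correlation kernel is available. We ask whether (\ref{exp}) still holds, and how its coefficients relate to the limit.

\subsection{Relationship to earlier work}
The closest work is that of Forrester and Shen \cite{FS25}. For $\beta=1,2,4$ they obtained (\ref{exp}), and used Painlev\'e characterisations to prove
\begin{equation}\label{conj}
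\mathcal P^{\rm bulk}_1(s;\xi)=-\frac1{6\beta}\frac{d^2}{ds^2}\Big(s^2\mathcal P^{\rm bulk}_0(s;\xi)\Big).
\end{equation}
For even $\beta$ they proved the expansion and (\ref{conj}) for the two-point function, and showed that its higher corrections are combinations of derivatives of the limit. They conjectured (\ref{conj}) for all $\beta>0$ \cite[\S4.3]{FS25}. They also reported finding no analogue for $\mathcal P_2^{\rm bulk}$ when $\beta=2$ and $\xi\ne0$ \cite[Remark 2.1]{FS25}.

Higher order relations of this type are known at the spectrum edges for classical $\beta$. For the soft edge see Bornemann \cite{Bo25}. At the Jacobi hard edge, Forrester, Rahman and Shen \cite{FRS26} give expansions for even $\beta$, the operators for the first two corrections when $\beta=2$, and the operator for the first correction when $\beta=1,4$.

For general $\beta$, Valk\'o and Vir\'ag \cite{VV20} constructed a quantitative coupling of (\ref{pdf}) with its limit. Stochastic representations of the limiting correlations are due to Qu and Valk\'o \cite{QV25} and to Assiotis and Najnudel \cite{AN26}. Fang \cite{Fa26} computed the first terms of their short distance expansion. Li, Qu, Valk\'o and Vir\'ag \cite{LQVV26} proved that the limiting two-point function is holomorphic in $\re\beta>0$. We know of no earlier proof, for general $\beta$, of the existence of even the term $l=1$ in (\ref{exp}).

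Several of our tools are borrowed. The series of Section \ref{S3} is built from Hadamard finite parts, and is a general $\beta$ counterpart of the conformal block expansion of the sine kernel determinant in \cite{GIL13}. Section \ref{S4} uses Whittaker modules \cite{Ko78,OW09} and the null vector equation of Belavin, Polyakov and Zamolodchikov \cite{BPZ84}. It is guided by the description of irregular vectors as collision limits \cite{GT12}, and the residue argument in it is in the spirit of Zamolodchikov's recursion \cite{Za84}. The characterisation of averaged products of characteristic polynomials by differential equations is due to Kaneko \cite{Ka93}.

\subsection{Summary of results}
Section \ref{S2} contains the main result, Proposition \ref{P2.1}. For every $\beta>0$ it gives an expansion to all orders in $1/N^2$, with coefficients obtained from the limit by differential operators, for a class of statistics containing (\ref{gen}) and all $n$-point correlations. It also shows that all these limits are holomorphic in $\re\beta>0$. Corollary \ref{C2.1} contains the conjecture (\ref{conj}) and the formula at order $1/N^4$. Corollary \ref{C2.2} gives the sharp rate in total variation. The spectral form factor, which is also studied in \cite{FS25}, is not a local statistic and is not treated here.

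The proof has three steps. In Section \ref{S3}, for non-real $\beta$, each statistic is written as a sum of $N$-independent functionals of explicit power series. In Section \ref{S4} we construct the operators and show that they generate the $N$ dependence of these power series. In Section \ref{S5} the sum is estimated on a closed contour in the $\beta$ plane, and the maximum principle gives the result inside. Two calculations are deferred to Appendices A and B.

\section{Bulk scaled spacings and correlations for general $\beta$}\label{S2}
Take points $x_1<\dots<x_r$, labels $\delta_1,\dots,\delta_r\in\{0,1\}$ and parameters $\xi_1,\dots,\xi_{r-1}\in\mathbb C$. Put $n=\sum_i\delta_i$, and let $x_\delta$ list the $x_i$ with $\delta_i=1$. Let $\omega_x(y)$ equal $1-\xi_i$ on $(x_i,x_{i+1})$, and $1$ outside $(x_1,x_r)$. Define
\begin{equation}\label{Q}
Q_N(x)=\frac{N!}{(N-n)!}\int_{[-N/2,N/2]^{N-n}}p_{\beta,N}(x_\delta,y)\prod_j\omega_x(y_j)\,dy,
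\end{equation}
with $Q_N=0$ if $n>N$. This makes sense for complex $\beta$ with $\re\beta>0$. If all $\delta_i=1$ and all $\xi_i=0$, it is the $n$-point correlation function. If $r=2$, it is $\mathcal E_N$ for $\delta=(0,0)$ and $\mathcal P_N$ for $\delta=(1,1)$. If $\delta=(0,1,\dots,1,0)$ and all $\xi_i=1$, it is a J\'anossy density of $(x_1,x_r)$.

Introduce the operators
\begin{equation}\label{ell}
\ell_k=\pi^k\sum_{i=1}^r\Big(x_i^{k+1}\frac{\partial}{\partial x_i}+(k+1)\delta_ix_i^k\Big),\qquad k\ge-1,
\end{equation}
which satisfy $[\ell_j,\ell_k]=(k-j)\ell_{j+k}$. We say that a monomial $\ell_{k_1}\cdots\ell_{k_j}$ has \emph{degree} $\sum_ik_i$ and \emph{weight} $\sum_i(k_i+1)$.

\begin{prop}\label{P2.1}
There are noncommutative polynomials $U_0=1,U_1,U_2,\dots$ in $\ell_0,\ell_1,\dots$, with coefficients in $\mathbb Q[\beta,1/\beta]$ and independent of $r$, $\{\delta_i\}$ and $\{\xi_i\}$, with the following properties.
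\begin{enumerate}
\item[(a)] $U_l$ is a combination of monomials of even degree and weight at most $2l$. In particular
\begin{align}
U_1&=-\frac1{6\beta}\ell_0(\ell_0-1),\label{U1}\\
U_2&=\chi_\beta(\ell_0)\,\ell_0(\ell_0-1)+\frac{3\ell_1^2-4\ell_2\ell_0-2\ell_2}{180\beta},\qquad
\chi_\beta(t):=\frac{t(5t-29)}{360\beta^2}+\frac{\beta^2+2\beta+4}{60\beta^3}.\label{U2}
\end{align}
\item[(b)] For each $\beta>0$ the limit $Q_\infty=\lim_{N\to\infty}Q_N$ exists and is smooth on $x_1<\dots<x_r$. For all fixed $L\ge1$ and $R\ge1$,
\begin{equation}\label{main}
Q_N(x)=\sum_{l=0}^{L-1}\frac1{N^{2l}}U_lQ_\infty(x)+{\rm O}(N^{-2L}).
\end{equation}
The error is uniform in $r$, in $\{\delta_i\}$, and in $|x_i|<R$, $|\xi_i|\le R$. This remains true after applying any fixed product of the operators (\ref{ell}).
\item[(c)] Statement (b) holds locally uniformly for complex $\beta$ with $\re\beta>0$, and $Q_\infty$ is holomorphic in $\beta$ there.
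\end{enumerate}
\end{prop}

The proof occupies Sections \ref{S3}--\ref{S5}. For $\beta>0$, the boundedness of $\mathcal E_N(s;\xi)$ at negative $\xi$ gives uniform exponential moments for the number of points in an interval. Hence $Q_\infty$ is the corresponding statistic of ${\rm Sine}_\beta$.

\begin{cor}\label{C2.1}
For every $\beta>0$ the expansions (\ref{exp}) hold, uniformly for bounded $s>0$ and $\xi\in\mathbb C$, and the conjecture (\ref{conj}) is true. Moreover, with $D=s\frac d{ds}$,
\begin{equation}\label{P2}
\mathcal P_2^{\rm bulk}(s;\xi)=\frac{d^2}{ds^2}\bigg[\Big(\chi_\beta(D)-\frac{\pi^2s^2}{180\beta}\Big)\Big(s^2\mathcal P_0^{\rm bulk}(s;\xi)\Big)\bigg].
\end{equation}
For each $l\ge1$ there are polynomials $\chi_{l,j}$ of degree at most $2l-2j$, independent of $\xi$, such that
\begin{equation}\label{El}
\mathcal E_l^{\rm bulk}(s;\xi)=\sum_{j=0}^{l-1}(\pi s)^{2j}\chi_{l,j}(D)\,\mathcal E_0^{\rm bulk}(s;\xi).
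\end{equation}
\end{cor}

\begin{proof}
The expansions are cases of (\ref{main}) with $r=2$. For $\delta=(0,0)$ and $k\ge0$ the vector field $\ell_k$ is tangent to the line $(x_1,x_2)=(0,s)$, where it acts as $(\pi s)^kD$. Thus (a) gives (\ref{El}). Also $3\ell_1^2-4\ell_2\ell_0-2\ell_2$ acts as $-\pi^2s^2D(D-1)$. Since $D(D-1)\mathcal E_0^{\rm bulk}=\xi^2s^2\mathcal P_0^{\rm bulk}$, differentiating $U_1\mathcal E_0^{\rm bulk}$ and $U_2\mathcal E_0^{\rm bulk}$ twice gives (\ref{conj}) and (\ref{P2}) for $\xi\ne0$. The case $\xi=0$ follows by continuity.
\end{proof}

\begin{cor}\label{C2.2}
Fix $\beta,s>0$. The total variation distance between the restrictions to $(0,s)$ of (\ref{pdf}) and of ${\rm Sine}_\beta$ equals $\tau N^{-2}+{\rm O}(N^{-4})$, with $0<\tau=\tau(\beta,s)<\infty$.
\end{cor}

\begin{proof}
The distance is half the sum over $k$ of the $L^1$ distances between the $k$-point J\'anossy densities, taken on simplices of volume $s^k/k!$. As (\ref{main}) is uniform in $k$, the formula holds with $\tau=\frac12\sum_k\int|U_1Q_\infty|<\infty$.

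Suppose $\tau=0$. Then $\mathcal E_1^{\rm bulk}(t;\xi)=0$ for $t<s$ and $0\le\xi\le1$, so by (\ref{U1}) each $E_\infty(k;t)$ is affine in $t$. For $k\ge2$ it is also ${\rm O}(t^2)$, because the two-point function is bounded, and so it vanishes. But by \cite{HV17} the probability of at least $k$ points of ${\rm Sine}_\beta$ in a fixed interval is $e^{-\kappa k^2\log k+{\rm O}(k^2)}$, which is positive.
\end{proof}

\begin{remark} ${}$\\
1.~At density $\rho$ the limiting statistic is $\rho^nQ_\infty(\rho x)$. Thus (\ref{U1}) says that the first correction is always $-\frac1{6\beta}\partial_\rho^2$ of the limit, evaluated at $\rho=1$.\\
2.~As a check, put $\beta=2$ and substitute in (\ref{P2}) the small $s$ series for $\mathcal P_0^{\rm bulk}$ from \cite[\S2]{FS25}. The result is
\[
-\frac{\pi^4s^4}{15}+\frac{\pi^6s^6}{45}-\frac{\pi^6\xi s^7}{450}-\frac{2\pi^8s^8}{675}+\frac{44\pi^8\xi s^9}{70875}+{\rm O}(s^{10}),
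\]
which is the series for $\mathcal P_2^{\rm bulk}$ listed there. At $\xi=0$, (\ref{P2}) gives $-\frac1{15}(\pi s)^2\sin^2\pi s$, in agreement with the kernel.
\end{remark}

\section{An exact series for non-real $\beta$}\label{S3}
From now on all lengths are multiplied by $\pi$. This removes the factor $\pi^k$ from (\ref{ell}) and multiplies $Q_N$ by $\pi^{-n}$. We put
\[
h=\frac1N,\qquad S(x)=\frac{\sin hx}{h},\qquad V(u)=\prod_{i<j}|u_i-u_j|,\qquad \gamma_j=\Gamma(\kappa j+1).
\]
The PDF becomes $p_{\beta,N}=(h/\pi)^N\gamma_1^N\gamma_N^{-1}\prod_{j<k}|2hS(x_j-x_k)|^\beta$ on $[-\pi N/2,\pi N/2]^N$. We fix $R\ge1$ and assume $|x_i|<R$, $|\xi_i|\le R$ and $N>3R$.

In this section $\re\beta>0$ and $\im\beta\ne0$. We split the eigenvalues into those inside and those outside a window $(-T,T)$, expand both parts in powers of $T$, and use that $Q_N$ does not depend on $T$.

\subsection{Constant terms}
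Let $u=(u_1,\dots,u_m)$, where $m=0$ is allowed. Call a series
\begin{equation}\label{adm}
F(u,T)=\sum c_{\mu,p,l}\,u^\mu T^{p\beta+l},\qquad \mu\in\mathbb Z_{\ge0}^m,\quad p\in\mathbb Z_{\ge0},\quad l\in\mathbb Z,
\end{equation}
\emph{admissible} on an interval of positive $T$ if $p$ is bounded, if $l\ge0$ whenever $p=0$, and if
\[
\|F\|_T:=\sum|c_{\mu,p,l}|\,T^{|\mu|+p\re\beta+l}
\]
is finite on that interval. The sum of such a series determines its coefficients. Indeed it has the form $\sum_pT^{p\beta}\phi_p$ with convergent Laurent series $\phi_p$, and continuation around $T=0$ multiplies the summands by the distinct numbers $e^{2\pi ip\beta}$.

We can therefore define the constant term $\CT F=\sum_\mu c_{\mu,0,0}u^\mu$. The norm is submultiplicative, and the conditions on $(p,l)$ give
\begin{equation}\label{mult}
\CT(F_1F_2)=\CT F_1\,\CT F_2 .
\end{equation}
We will repeatedly use that $\sum_k|\binom\beta k|$ converges, locally uniformly in $\re\beta>0$.

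\subsection{The eigenvalues outside the window}
For $0\le m\le N$, $0<T<\pi N/2$ and $u\in[-T,T]^m$, define $H_m$ by
\[
V(u)^\beta H_m(u,T)=\frac{N!}{(N-m)!}\int_{T<|y_j|<\pi N/2}p_{\beta,N}(u,y)\,dy .
\]
The zeros of $S$ are the points of $\pi N\mathbb Z$. Hence $H_m(\cdot,T)$ extends to a symmetric holomorphic function on the polydisc $|u_i|<T$.

\begin{prop}\label{P3.1}
$H_m$ is admissible on $(0,\pi N/2)$, and all its terms have $l\ge-|\mu|$. Its coefficients are holomorphic in $\beta$, and $\|H_m\|_T$ is locally bounded in $\beta$.
\end{prop}

\begin{proof}
We use downward induction on $m$. The function $H_N$ is independent of $T$ and holomorphic for $|u_i|<\pi N/2$, so it has these properties. For $m<N$,
\[
\frac{\partial}{\partial T}H_m(u,T)=-\sum_\pm T^{m\beta}\prod_{i=1}^m\Big(1\mp\frac{u_i}T\Big)^\beta H_{m+1}\big((u,\pm T),T\big).
\]
After binomial expansion the right side has finite norm and terms with $l\ge-|\mu|$. It is admissible, since for $m\ge1$ every term has $p\ge1$, while for $m=0$ the product is empty.

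Integrating term by term divides the coefficients by $p\beta+l+1$, which has modulus at least $\min(1,|\im\beta|)$. This gives an admissible primitive $F$ with $l\ge-|\mu|$. The difference $H_m-F$ is independent of $T$. It is therefore holomorphic for $|u_i|<\pi N/2$, and has finite norm for each $T$. All these bounds are locally uniform in $\beta$, so the coefficients are holomorphic by Vitali's theorem.
\end{proof}

Put $G_{m,N}=\CT H_m$ for $m\le N$, and $G_{m,N}=0$ for $m>N$. To evaluate it we use the Jack symmetric functions $J_\lambda$ with parameter $\alpha=1/\kappa$. Write $J_\lambda[X]$ for the value of $J_\lambda$ when the power sums are given the values $\mathsf p_k[X]$. Let $a(\square)$ and $l(\square)$ be the arm and leg lengths of a box of $\lambda$. From \cite{St89},
\begin{gather}
\sum_\lambda\frac{J_\lambda[X]J_\lambda[Y]}{j_\lambda}=\exp\sum_{k\ge1}\frac{\mathsf p_k[X]\mathsf p_k[Y]}{\alpha k},\label{cauchy}\\
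j_\lambda=\prod_{\square\in\lambda}\big(\alpha a(\square)+l(\square)+1\big)\big(\alpha a(\square)+l(\square)+\alpha\big).\nonumber
\end{gather}
Let $[t]_\lambda=\prod_{(i,j)\in\lambda}(t+j-1-\kappa(i-1))$. For $m\ge1$ define
\begin{gather}
F_m(u;h)=e^{-i\beta(1-mh)\sum_ju_j}\sum_\lambda\frac{[-m\kappa]_\lambda}{[-2m\kappa]_\lambda}\frac{J_\lambda[X]J_\lambda[Y]}{j_\lambda},\label{F}\\
\mathsf p_k[X]=h^{k-1}(1-mh),\qquad \mathsf p_k[Y]=-2\sum_{j=1}^m\Big(\frac{1-e^{2ihu_j}}h\Big)^k,\nonumber\\
\Phi_m(u;h)=F_m(u;h)\prod_{i<j}\Big(\frac{S(u_i-u_j)}{u_i-u_j}\Big)^\beta.\nonumber
\end{gather}
These are power series in $u$ whose coefficients are polynomial in $h$ and rational in $\kappa$. We set $\Phi_0=1$.

\begin{prop}\label{P3.2}
For $0\le m\le N$ we have $G_{m,N}(u)=c_m\,a_m(N)\,\Phi_m(u;1/N)$, where
\begin{equation}\label{ca}
c_m=\Big(\frac{\gamma_1}\pi\Big)^m\beta^{\kappa m(m-1)}\prod_{k=0}^{m-1}\frac{\gamma_k}{\gamma_{m+k}},\qquad
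a_m(N)=\prod_{k=1}^{m-1}\frac{\Gamma(\kappa(N+k)+1)}{\Gamma(\kappa(N-k))\,(\kappa N)^{2\kappa k+1}}.
\end{equation}
\end{prop}

\begin{proof}
Fix $\mu$. By analytic continuation in each of the two quadrants, it suffices to compare the coefficients of $u^\mu$ when $\re\beta>|\mu|$. In the coefficient of $u^\mu$ in $H_m$, every nonconstant power of $T$ then has an exponent with positive real part. So its constant term is its limit as $T\to0$. For $m=0$ this limit is $1$.

For $m\ge1$ the limit is found by expanding the integrand in $u$ and integrating the $M=N-m$ variables $y_j$ over the whole circle. We have
\[
\frac{S(y_j-u_k)}{S(y_j)}=e^{-ihu_k}(1-t_kw_j),\qquad t_k=1-e^{2ihu_k},\quad w_j=\frac1{1-e^{i\theta_j}},\quad\theta_j=2hy_j .
\]
Thus we must integrate polynomials in $w$ of degree at most $|\mu|$ against the weight
\begin{equation}\label{wt}
\prod_{j=1}^M|1-e^{i\theta_j}|^{m\beta}\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta\prod_{j=1}^M\frac{d\theta_j}{2\pi},
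\end{equation}
and these integrals converge absolutely. By the Morris integral \cite[Eq.~(4.4)]{Fo10}, the mass of (\ref{wt}) is
\[
\prod_{j=0}^{M-1}\frac{\gamma_{j+2m}\gamma_{j+1}}{\gamma_{j+m}^2\gamma_1}
=\frac{\gamma_N}{\gamma_1^M}\prod_{k=0}^{m-1}\frac{\gamma_k}{\gamma_{m+k}}\prod_{k=1}^{m-1}\frac{\gamma_{N+k}}{\gamma_{N-k}} .
\]
Multiplying by the remaining constants $\frac{N!}{M!}(h/\pi)^m(2h)^{\kappa m(m-1)}\gamma_1^N/\gamma_N$ gives $c_ma_m(N)$.

The product $\prod_{j,k}(1-t_kw_j)^\beta$ is (\ref{cauchy}) for the power sums of $w$ and $-2$ times the power sums of $t$. By Appendix A, the normalised averages for (\ref{wt}) are
\begin{equation}\label{av}
\langle J_\lambda(w)\rangle=J_\lambda(1^M)\frac{[-m\kappa]_\lambda}{[-2m\kappa]_\lambda},\qquad \re\beta>|\lambda| .
\end{equation}
Since $h^{|\lambda|}J_\lambda(1^M)=J_\lambda[X]$, we obtain (\ref{F}). The pairs $(u_i,u_j)$ supply the remaining factor of $\Phi_m$.
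\end{proof}

\subsection{The eigenvalues inside the window}
For $m\ge n$, $T\ge R$ and a function $G$ of $m$ variables, put
\[
I_m[G](x,T)=\frac1{(m-n)!}\int_{[-T,T]^{m-n}}(V^\beta G)(x_\delta,y)\prod_j\omega_x(y_j)\,dy .
\]
Let $|G|_\rho$ be the supremum of $|G|$ on the polydisc $|u_i|<\rho$. With $f(t)=t^{k+1}$, define
\begin{equation}\label{hat}
\hat\ell_kG=\sum_if(u_i)\frac{\partial G}{\partial u_i}+\Big(\sum_if'(u_i)+\beta\sum_{i<j}\frac{f(u_i)-f(u_j)}{u_i-u_j}\Big)G .
\end{equation}
A hat on a polynomial in the $\ell_k$ will mean the same polynomial in the $\hat\ell_k$. Choose $0<\epsilon\le1$ with
\begin{equation}\label{dio}
|p\beta-l|\ge\epsilon/p\qquad\text{for all integers $p\ge1$ and $l$}.
\end{equation}

\begin{prop}\label{P3.3}
Let $G$ be symmetric and holomorphic for $|u_i|<3R$. Then $I_m[G]$ is an admissible series in $T$ on $[R,2R)$. Its constant term $\Lambda_m[G](x)$ is continuous in $x$, and
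\begin{equation}\label{Lam}
|\Lambda_m[G]|\le C^{m^2}|G|_{2R},\qquad \ell_k\Lambda_m[G]=\Lambda_m[\hat\ell_kG]\quad(k\ge-1),
\end{equation}
the latter in the sense of distributions. Here $C$ depends only on $R$, $\epsilon$ and a compact subset of $\re\beta>0$ containing $\beta$. Furthermore
\begin{equation}\label{series}
Q_N=\sum_{m\ge n}\Lambda_m[G_{m,N}].
\end{equation}
\end{prop}

\begin{proof}
Consider first a monomial $u^\mu$. Split the domain according to which $y_j$ lie in $[-R,R]$, and according to the signs of the others and the order of their moduli. There are at most $3^m(m-n)!$ pieces. On one piece let $v_1,\dots,v_k$ be the points in $[-R,R]$, including $x_\delta$. Let $v_{k+1},\dots,v_m$ be the others, with moduli $R<t_{k+1}<\dots<t_m<T$. For $j>k$ expand
\[
\prod_{i<j}|v_j-v_i|^\beta=t_j^{(j-1)\beta}\prod_{i<j}(1-v_i/v_j)^\beta
\]
by the binomial theorem. The absolute values of all the resulting coefficients sum to at most $C^{m^2}$. Each term depends on the $t_j$ through $\prod_jt_j^{b_j-1}$, where $b_j\in(j-1)\beta+\mathbb Z$, and $b_1\ge1$ if $k=0$.

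Integrate over $t_m,t_{m-1},\dots,t_{k+1}$ in turn. This produces $2^{m-k}$ terms. Up to sign, each is the value of $\prod_jt_j^{b_j}$ at a point
\[
t_{k+1}=\dots=t_{k'}=R,\qquad t_{k'+1}=\dots=t_m=T,
\]
divided by $m-k$ sums of consecutive $b_j$. By (\ref{dio}) each such sum has modulus at least $\epsilon/m^2$. At such a point all the expanded ratios satisfy $|v_i/v_j|\le1$. The exponent of $T$ is $b_{k'+1}+\dots+b_m$. It has $p\ge1$ unless the sum is empty, or $m=1$ and it equals $b_1\ge1$. After the remaining integrations over $[-R,R]$, we find that $I_m[u^\mu]$ is admissible, with coefficients continuous in $x$, and
\begin{equation}\label{mon}
\|I_m[u^\mu]\|_T\le C^{m^2}T^{|\mu|},\qquad R\le T\le2R .
\end{equation}
Cauchy's estimates for the Taylor coefficients of $G$ now give the admissibility of $I_m[G]$. Taking $T=R$ gives the bound in (\ref{Lam}).

Next move all the $x_i$ and $y_j$ by the flow of the vector field $f(t)=t^{k+1}$. This leaves $\omega_x(y_j)$ unchanged. Changing variables and differentiating at time zero gives
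\[
\ell_kI_m[G]=I_m[\hat\ell_kG]-\sum_\pm\pm f(\pm T)\,T^{(m-1)\beta}I_{m-1}\Big[G(u,\pm T)\prod_{i<m}(1\mp u_i/T)^\beta\Big],
\]
where the sum is absent if $m=n$. By (\ref{mon}) the sum has finite norm. For $m\ge2$ all its terms have $p\ge1$. For $m=1$ it is the odd power series $f(T)G(T)-f(-T)G(-T)$. In both cases its constant term is zero. The norm bounds are uniform in $x$, so $\CT$ commutes with integration against a test function of $x$. This proves the identity in (\ref{Lam}).

Finally, sorting (\ref{Q}) by the number of points in $(-T,T)$ gives $Q_N=\sum_mI_m[H_m(\cdot,T)]$ for $R<T<2R$. Write $H_m=\sum_\mu H_{m,\mu}(T)u^\mu$. By (\ref{mon}),
\[
\sum_\mu\|H_{m,\mu}\|_T\,\|I_m[u^\mu]\|_T\le C^{m^2}\|H_m\|_T<\infty .
\]
We may therefore take constant terms term by term, and (\ref{mult}) gives (\ref{series}).
\end{proof}

\section{Functional form of the corrections}\label{S4}
In (\ref{series}) only $G_{m,N}$ depends on $N$. In view of (\ref{Lam}), we seek operators, independent of $m$, which produce its large $N$ expansion from its limit. In this section $h$ is a formal variable unless stated otherwise.

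\subsection{Construction of the operators}
We work over $\mathbb Q[\kappa,1/\kappa]$. Extend the $\ell_k$, as abstract symbols, to the Virasoro algebra with central charge $\mathsf c=13-6\kappa-6/\kappa$. Defining $\ell(f)$ by linearity from $\ell(x^{k+1})=\ell_k$, $k\in\mathbb Z$, its relations are
\begin{equation}\label{vir}
[\ell(g),\ell(f)]=\ell(gf'-g'f)+\frac{\mathsf c}{12}\Res(gf'''),
\end{equation}
where $\Res$ is the coefficient of $1/x$. Let $\W$ be the module induced from a vector $\vv$ with $\ell_{-2}\vv=-\kappa\vv$, and $\ell_k\vv=0$ for all other $k<0$. By the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials in $\ell_0,\ell_1,\dots$ applied to $\vv$ form a basis. Let $\W_p$ be the span of those of weight at most $p$, with $\W_p=0$ for $p<0$. The associated graded space is the ring of commutative polynomials in $\ell_0,\ell_1,\dots$.

For $k\ge0$ put
\[
f_k(x)=\frac{(-1)^k}{k!}\frac{d^k}{dx^k}(h\cot hx),\qquad
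e_k=\ell(f_k)+\Big(\kappa-\frac{h^2}6\Big)\delta_{k,0},\qquad
d_k=e_k|_{h=0}=\ell_{-k-2}+\kappa\delta_{k,0}.
\]

\begin{prop}\label{P4.1}
There is a unique series $U=\sum_{l\ge0}h^{2l}U_l$ of polynomials in $\ell_0,\ell_1,\dots$, with $U_0=1$ and no constant term in $U_l$ for $l\ge1$, such that $e_kU\vv=0$ for all $k\ge0$. Each $U_l$ consists of monomials of even degree and weight at most $2l$. Moreover $\ell_{-1}U\vv=0$.
\end{prop}

\begin{proof}
For $j\ge-1$ the operator $\ell_j$ raises weight by at most $j+1$. We claim that $d_k\W_p\subset\W_{p-k-1}$, and that $d_k$ acts on the graded ring as $-2\kappa(k+1)\partial/\partial\ell_k$. This follows by induction on the length of a monomial, because for $j\ge0$ and $\ww\in\W_{p-j-1}$, (\ref{vir}) gives
\[
d_k\ell_j\ww\equiv\ell_jd_k\ww-2\kappa(k+1)\delta_{j,k}\ww\pmod{\W_{p-k-2}} .
\]
In particular, only multiples of $\vv$ are annihilated by all $d_k$. Note also that the coefficient of $h^{2j}$ in $e_k$ raises weight by at most $2j-k-1$.

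Since $f_0'=-(f_0^2+h^2)=-f_1$, each $f_k$ is a monic polynomial of degree $k+1$ in $f_0$ over $\mathbb Q[h^2]$, and $f_1,f_2,\dots$ form a basis of the polynomials divisible by $f_1$. These have zero residue. Both $f_jf_k'-f_j'f_k$ and $f_jf_k'''$ are divisible by $f_1$. Hence $[e_j,e_k]$ is a $\mathbb Q[h^2]$-combination of $e_1,e_2,\dots$, which at $h=0$ reduces to $(j-k)d_{j+k+2}$.

Suppose that $\Omega=\sum_{i<l}h^{2i}U_i\vv$ has been found, with $U_i\vv\in\W_{2i}$ and $e_k\Omega=h^{2l}\rr_k+{\rm O}(h^{2l+2})$. Then $\rr_k\in\W_{2l-k-1}$, and the commutation relations give
\begin{equation}\label{coc}
d_j\rr_k-d_k\rr_j=(j-k)\rr_{j+k+2}.
\end{equation}
Consider any family $\rr_k\in\W_{p-k-1}$ satisfying (\ref{coc}). The right side lies in $\W_{p-j-k-3}$, so the leading parts of the $\rr_k/(k+1)$ are the components of a closed polynomial one-form. The Poincar\'e lemma gives $\ww\in\W_p$ with $\rr_k-d_k\ww\in\W_{p-k-2}$ for all $k$. This new family again satisfies (\ref{coc}). Descending from $p=2l$ to $p=0$, we obtain $U_l\vv\in\W_{2l}$ with $d_kU_l\vv=-\rr_k$. It is unique once its constant term is removed.

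The same uniqueness shows that every solution of the equations $e_k\Omega=0$ is a scalar power series times $U\vv$. The involution $\ell_k\mapsto(-1)^k\ell_k$ acts on $\W$ fixing $\vv$, and sends $e_k$ to $(-1)^ke_k$. So it fixes $U$, which means that all degrees are even. Finally $[\ell_{-1},e_k]=-(k+1)e_{k+1}$, so $\ell_{-1}U\vv$ is also a solution. It is odd under the involution, and hence is zero.
\end{proof}

\subsection{A differential equation preserved by the operators}
Now let $\kappa>0$. Let $\ell(f)$, for polynomial $f$, act on functions of $z_1>\dots>z_q$ as
\[
\mathcal L(f)=\sum_{i=1}^q\big(f(z_i)\partial_i+\eta_if'(z_i)\big),\qquad \eta_1=\eta:=\frac3{2\beta}-\frac12,
\]
with $\eta_2,\dots,\eta_q$ arbitrary. Define
\[
B_h=\kappa\partial_1^2+\sum_{i=2}^q\Big(h\cot(h(z_i-z_1))\,\partial_i-\frac{\eta_i}{S(z_i-z_1)^2}\Big)+\kappa-\frac{h^2}{2\beta}.
\]

\begin{prop}\label{P4.2}
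Let $Z$ be a smooth function, or a formal series of smooth homogeneous functions. If $Z$ is translation invariant and $B_0Z=0$, then $UZ$ is translation invariant and $B_hUZ=0$.
\end{prop}

\begin{proof}
Define $\sigma(P\vv)=PZ$ for polynomials $P$ in $\ell_0,\ell_1,\dots$. As $\ell_{-1}$ annihilates both $\vv$ and $Z$, we have $\sigma\ell(f)=\mathcal L(f)\sigma$ for every polynomial $f$. Thus $\ell_{-1}U\vv=0$ gives the translation invariance.

Write $z=z_1$, $B=B_0-\kappa$ and $g(x)=1/(x-z)$. Let $\ell(g)=\sum_{k\ge0}z^k\ell_{-k-2}$, which is a finite sum on each vector. Powers of $z$ inside $\sigma$ or $\mathcal L$ are understood to multiply from the left. For a polynomial $f$,
\[
\varphi(x):=gf'-g'f-f(z)\partial_zg-2f'(z)g=\frac{f'(x)-2f'(z)}{x-z}+\frac{f(x)-f(z)}{(x-z)^2}
\]
is a polynomial, with $\varphi(z)=\frac32f''(z)$ and $\varphi'(z)=\frac23f'''(z)$. The part of $B$ other than $\kappa\partial_z^2$ consists of the terms $i\ge2$ of $\mathcal L(g)$. Also
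\[
[\kappa\partial_z^2,f\partial_z+\eta f']=2\kappa f'\partial_z^2+\kappa(1+2\eta)f''\partial_z+\kappa\eta f''' .
\]
Since $\kappa(1+2\eta)=\frac32$ and $(\kappa-\frac23)\eta=\frac{\mathsf c}{12}$, it follows that
\begin{equation}\label{com}
[B,\mathcal L(f)]=2f'(z)B+\mathcal L(\varphi)+\frac{\mathsf c}{12}f'''(z).
\end{equation}

We claim that $B\sigma(\ww)=\sigma(\ell(g)\ww)$ for all $\ww\in\W$. For $\ww=\vv$ this is $B_0Z=0$. If it holds for $\ww$, then (\ref{com}), (\ref{vir}) and $\Res(gf''')=f'''(z)$ give
\begin{align*}
B\sigma(\ell(f)\ww)&=\sigma\Big(\Big(\ell(f)\ell(g)+f(z)\ell(\partial_zg)+2f'(z)\ell(g)+\ell(\varphi)+\frac{\mathsf c}{12}f'''(z)\Big)\ww\Big)\\
&=\sigma(\ell(g)\ell(f)\ww).
\end{align*}
The claim follows by induction.

Finally let $g_1(x)=h\cot(h(x-z))-g(x)$. This is a polynomial at each order in $h$, with $g_1(z)=0$ and $g_1'(z)=-h^2/3$. Hence $B_h=B+\mathcal L(g_1)+\kappa-h^2/6$. As $g+g_1=\sum_kz^kf_k$, we conclude that $B_hUZ=\sum_kz^k\sigma(e_kU\vv)=0$.
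\end{proof}

\subsection{The part of degree zero, and the first two corrections}
Let $A(\ell_0;h)$ be the part of $U$ of degree zero, and put $\Delta_\nu=\nu+\kappa\nu(\nu-1)$. Since $(\nu-\frac12+\frac1\beta)^2=\Delta_\nu/\kappa+(\frac12-\frac1\beta)^2$, we can define polynomials $s_p$ by
\begin{equation}\label{sp}
\sum_{p\ge0}s_p(\Delta_\nu)\frac{t^{2p}}{(2p)!}=\frac{\cosh((\nu-\frac12+\frac1\beta)t)-\cosh((\frac12-\frac1\beta)t)}{4\sinh(t/2)\sinh(t/\beta)} .
\end{equation}
Here $s_p$ has degree $p+1$ and $s_p(0)=0$. Explicitly,
\begin{equation}\label{s12}
s_1(\Delta)=\frac{\Delta(\Delta-1)}{6\beta},\qquad s_2(\Delta)=\frac{\Delta(\Delta-1)(4\beta\Delta-\beta^2-2\beta-4)}{30\beta^3}.
\end{equation}

\begin{prop}\label{P4.3}
We have
\begin{equation}\label{A}
\log A(\Delta;h)=-\sum_{p\ge1}s_p(\Delta)\frac{h^{2p}}p .
\end{equation}
Consequently $A(\Delta_m;1/N)$ is the large $N$ expansion of $a_m(N)$, and (\ref{U1}), (\ref{U2}) hold.
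\end{prop}

\begin{proof}
Take $q=2$, $x=z_1-z_2$ and $\eta_2=\kappa\nu(\nu-1)+\frac12-\frac1{2\beta}$. With $Z=S(x)^{-1/\beta}y(x)$, the equation $B_hZ=0$ becomes $y''+y=\nu(\nu-1)y/S^2$. From $(S^a)''=a(a-1)S^{a-2}-a^2h^2S^a$ we obtain the solution
\[
y_\nu=\sum_{p\ge0}\frac{\prod_{i=0}^{p-1}(h^2(\nu+2i)^2-1)}{4^p\,p!\,(\nu+\frac12)_p}\,S^{\nu+2p}.
\]
Let $Z_{\nu,h}=S^{-1/\beta}y_\nu$. Its leading term is an eigenfunction of $\ell_0$ with eigenvalue $\nu-\frac1\beta+\eta+\eta_2=\Delta_\nu$. For $2\nu\notin\mathbb Z$, Proposition \ref{P4.2} and the uniqueness of Frobenius solutions give
\begin{equation}\label{two}
UZ_{\nu,0}=A(\Delta_\nu;h)Z_{\nu,h}.
\end{equation}
After division by $x^{\nu-1/\beta}$, the coefficients of both sides are rational in $\nu$. So (\ref{two}) also holds at $\nu=\frac12+j$, $j=1,2,\dots$.

At $\nu=\frac12-j$, where $\eta_2$ takes the same value, $y_\nu$ has a simple pole. Its residue is $\prod_{i=1}^j(1-(i-\frac12)^2h^2)\,y_{1/2+j}$ times a nonzero constant independent of $h$. Taking residues in (\ref{two}) therefore gives
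\[
A(\Delta_{1/2+j};h)=A(\Delta_{1/2-j};h)\prod_{i=1}^j\big(1-(i-\tfrac12)^2h^2\big).
\]
The exponential of the right side of (\ref{A}) satisfies the same relation. Indeed the values of (\ref{sp}) at $\nu=\frac12\pm j$ differ by $\sinh(jt)/(2\sinh(t/2))=\sum_{i=1}^j\cosh((i-\frac12)t)$.

Thus, at each order in $h$, the difference of the two sides of (\ref{A}) is a real polynomial in $\Delta$ which takes equal values at $\Delta_{1/2\pm j}=\frac12\pm j+\kappa(j^2-\frac14)$ for all $j$. A nonconstant polynomial is eventually strictly monotone, so this one is constant. It vanishes at $\Delta=0$, which proves (\ref{A}).

Stirling's series, with Bernoulli polynomials $\mathsf B_j$, gives
\begin{equation}\label{stir}
\log a_m(N)\sim-\sum_{p\ge1}\frac1{p(2p+1)(\kappa N)^{2p}}\sum_{k=0}^{m-1}\mathsf B_{2p+1}(1+\kappa k).
\end{equation}
Now
\[
\sum_{p\ge0}\mathsf B_{2p+1}(1+\kappa k)\frac{(t/\kappa)^{2p}}{(2p+1)!}=\frac{\sinh((k+1/\beta)t)}{2\sinh(t/\beta)},
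\]
and the sum of this over $0\le k<m$ telescopes to (\ref{sp}) with $\nu=m$. So (\ref{stir}) is $\log A(\Delta_m;1/N)$.

The weight and parity conditions force $U_1$ to have degree zero. Hence $U_1=-s_1(\ell_0)$, which is (\ref{U1}). They force $U_2$ to be $\frac12(s_1(\ell_0)^2-s_2(\ell_0))$ plus a combination of $\ell_1^2$, $\ell_2\ell_0$ and $\ell_2$. For any polynomial $P$,
\[
\ell_{-1}P(\ell_0)\vv=0,\qquad \ell_{-1}\ell_1^2\vv=\ell_1(4\ell_0+2)\vv,\qquad \ell_{-1}\ell_2P(\ell_0)\vv=3\ell_1P(\ell_0)\vv .
\]
So $\ell_{-1}U_2\vv=0$ shows that the combination is $b(3\ell_1^2-4\ell_2\ell_0-2\ell_2)$ for some $b$. We have $e_1=\ell_{-3}+\frac13h^2\ell_{-1}+\frac1{15}h^4\ell_1+\cdots$. Also $\ell_{-3}\ell_1^2\vv=-8\kappa\ell_1\vv$, while $\ell_{-3}$ annihilates $P(\ell_0)\vv$ and $\ell_2P(\ell_0)\vv$. The coefficient of $h^4$ in $e_1U\vv=0$ thus reads $24\kappa b=\frac1{15}$. With (\ref{s12}) this gives (\ref{U2}).
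\end{proof}

\subsection{Application to the Jack series}

\begin{prop}\label{P4.4}
For every $m\ge0$, as formal power series in $u$ and $h$,
\begin{equation}\label{key}
\hat U\Phi_m(u;0)=A(\Delta_m;h)\,\Phi_m(u;h).
\end{equation}
In particular $\Phi_m$ is even in $h$.
\end{prop}

\begin{proof}
The case $m=0$ is trivial, so let $m\ge1$. The coefficient of $h^ju^\mu$ on either side is rational in $\beta$, and involves only terms of $\Phi_m$ of degree at most $|\mu|$ in $u$. It therefore suffices to prove (\ref{key}) for even integers $\beta$, modulo terms of degree at least $\beta$ in $u$.

Put $q=\beta m$ and $\eta_1=\dots=\eta_q=\eta$. For $h=1/N$ and $M=N-m\ge0$, let
\begin{equation}\label{Psi}
\Psi(z;h)\propto\int_{[-\pi N/2,\pi N/2]^M}\prod_{i=1}^q\prod_{j=1}^MS(y_j-z_i)\prod_{j<k}S(y_j-y_k)^\beta\,dy,\qquad\Psi(0;h)=1 .
\end{equation}
This is symmetric and translation invariant. By the proof of Proposition \ref{P3.2}, it agrees with $F_m(u;h)$ in degrees less than $\beta$ when $z$ consists of each $u_i$ repeated $\beta$ times. Appendix B shows that
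\begin{equation}\label{pde}
\Big(\kappa\partial_1^2+\sum_{i=2}^qh\cot(h(z_1-z_i))(\partial_1-\partial_i)+\kappa(1-m^2h^2)\Big)\Psi=0,
\end{equation}
and that this is equivalent to $B_hZ_h=0$ for $Z_h=\Psi\prod_{i<j}S(z_i-z_j)^{1/\beta}$.

We next show that (\ref{pde}) determines $\Psi$. Let $\mathcal D=\kappa\partial_1^2+\sum_{i\ge2}(z_1-z_i)^{-1}(\partial_1-\partial_i)$. Let $P\ne0$ be a symmetric, translation invariant, homogeneous polynomial of degree $d>0$, with leading term $z_1^pP_p(z_2,\dots,z_q)$ in $z_1$. Symmetry gives $d\le qp$. Translation invariance gives $\sum_{i\ge2}(\partial_1-\partial_i)P=q\partial_1P$. Expanding in $1/z_1$, the coefficient of $z_1^{p-2}$ in $\mathcal DP$ is
\[
\big(\kappa p(p-1)+qp-(d-p)\big)P_p\ne0 .
\]
So $\mathcal D$ is injective on such polynomials. Equation (\ref{pde}) expresses $\mathcal D$ of each homogeneous component of $\Psi$ linearly through the lower components, with coefficients polynomial in $h^2$. Hence the components are polynomials in $h^2$, and (\ref{pde}) holds identically in $h$. Moreover every symmetric, translation invariant power series solution over $\mathbb C[[h]]$ is a scalar multiple of $\Psi$.

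The operators $\mathcal L(f)$ preserve the space of symmetric power series multiplied by $V(z)^{1/\beta}$. So by Proposition \ref{P4.2} and this uniqueness, $UZ_0$ is a scalar multiple of $Z_h$. The eigenvalue of $\ell_0$ on $V(z)^{1/\beta}$ is $q\eta+q(q-1)/(2\beta)=\Delta_m$. Comparing leading terms gives $UZ_0=A(\Delta_m;h)Z_h$.

Divide this identity by $V(z)^{1/\beta}$. Then $\mathcal L(f)$ becomes
\[
\sum_if(z_i)\partial_i+\eta\sum_if'(z_i)+\frac1\beta\sum_{i<j}\frac{f(z_i)-f(z_j)}{z_i-z_j}.
\]
Now set $z$ equal to each $u_i$ repeated $\beta$ times. The coefficient of $f'(u_i)$ becomes $\beta\eta+(\beta-1)/2=1$, and that of each difference quotient of the $u_i$ becomes $\beta$. So the operator restricts to (\ref{hat}). Also $Z_h/V(z)^{1/\beta}$ restricts to $\Phi_m(u;h)$ in degrees less than $\beta$. This proves (\ref{key}).
\end{proof}

\section{Bulk scaling expansion for all $\beta$}\label{S5}
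Let $\mathcal R$ be a rectangle $\beta_1\le\re\beta\le\beta_2$, $|\im\beta|\le\beta_3$, where $0<\beta_1<\beta_2$ are quadratic irrationals and $\beta_3>0$. Every compact subset of $\re\beta>0$ lies inside such a rectangle. Let $\mathcal C$ be the boundary of $\mathcal R$ with its two real points removed. By Liouville's theorem on rational approximation, (\ref{dio}) holds on $\mathcal C$ with a single $\epsilon$. Constants below may depend on $\mathcal R$, $R$ and $L$, but not on $m$, $N$ or $\beta\in\mathcal C$.

\subsection{Estimates on the contour}

\begin{prop}\label{P5.1}
There is $h_0>0$ such that for all $m$ and all $\beta\in\mathcal C$, the function $\Phi_m(u;h)$ is holomorphic and bounded by $C^{m^2}$ on $|h|<h_0$, $|u_i|<3R$.
\end{prop}

\begin{proof}
We first show that $|[-m\kappa]_\lambda/[-2m\kappa]_\lambda|\le C^{|\lambda|}$. With $p=2m+i-1$ and $k=\lambda_i\ge1$, row $i$ contributes
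\[
\prod_{j=0}^{k-1}\frac{j-\kappa(p-m)}{j-\kappa p}.
\]
If $k\le\frac12p\re\kappa$, each factor is bounded. Otherwise $p\le Ck$, and the numerator has modulus at most $(Ck)^k$. By (\ref{dio}), the moduli of the denominators, in increasing order, are at least $\frac\epsilon{2p},\frac12,\frac22,\dots,\frac{k-1}2$. In both cases the row contributes at most $C^k$.

Next suppose $|\mathsf p_k[X]|\le K\rho^k$ for all $k$, and let $\mathsf H_\lambda$ be the product of the hook lengths of $\lambda$. For real $\alpha\in[1,2]$, apply (\ref{cauchy}) to $X$ and its complex conjugate, both scaled by $1/(\sqrt2\rho)$. All terms are nonnegative, and $j_\lambda\le4^{|\lambda|}\mathsf H_\lambda^2$. Thus
\[
|J_\lambda[X]|^2\le2^{K^2}(8\rho^2)^{|\lambda|}\mathsf H_\lambda^2 .
\]
By the Knop--Sahi formula \cite{KS97}, the coefficients of $J_\lambda$ in the monomial basis are polynomials in $\alpha$ of degree at most $|\lambda|$. Hence so is $J_\lambda[X]$. By Bernstein's inequality, on a fixed bounded subset of $\mathbb C$ a polynomial of degree at most $d$ is bounded by $C^d$ times its maximum on $[1,2]$. Therefore, for $\beta\in\mathcal R$,
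\[
|J_\lambda[X]|\le2^{K^2/2}(C\rho)^{|\lambda|}\mathsf H_\lambda .
\]
Also $|j_\lambda|\ge C^{-|\lambda|}\mathsf H_\lambda^2$, because $\re\alpha$ is bounded below by a positive constant on $\mathcal R$.

Assume $3Rh_0\le1$. In (\ref{F}) we may take $(K,\rho)=(m+1/h_0,h_0)$ for $X$, and $(K,\rho)=(2m,21R)$ for $Y$. The term $\lambda$ is then at most
\[
2^{(m+1/h_0)^2/2+2m^2}(C_0Rh_0)^{|\lambda|},
\]
where $C_0$ depends only on $\mathcal R$. There are at most $2^d$ partitions of $d$. So for $h_0$ small, independently of $m$, the sum converges uniformly and is at most $C^{m^2}$. The other factors of $\Phi_m$ are also holomorphic and at most $C^{m^2}$.
\end{proof}

\begin{prop}\label{P5.2}
Let $G_{m,\infty}=c_m\Phi_m(\cdot\,;0)$. For $\beta\in\mathcal C$, all $m\ge1$ and $N\ge N_0(\mathcal R,R)$,
\begin{equation}\label{est}
\Big|G_{m,N}-\sum_{l<L}N^{-2l}\hat U_lG_{m,\infty}\Big|_{3R}\le C^{m^2}m^{-\beta_1m^2/2}N^{-2L}.
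\end{equation}
Also $|\hat U_lG_{m,\infty}|_{3R}\le C^{m^2}m^{-\beta_1m^2/2}$ for $l<L$.
\end{prop}

\begin{proof}
Stirling's formula gives $\log|\gamma_j|=(\re\kappa)j\log j+{\rm O}(j)$. Since $(m+k)\log(m+k)-k\log k\ge m\log m$, (\ref{ca}) shows that
\[
|c_m|\le C^{m^2}m^{-\beta_1m^2/2}.
\]
By (\ref{key}), $\hat U_lG_{m,\infty}$ is the coefficient of $h^{2l}$ in $c_mA(\Delta_m;h)\Phi_m(u;h)$. The coefficients of $A(\Delta_m;h)$ are polynomials in $m$. So the second assertion follows from Proposition \ref{P5.1} and Cauchy's estimates.

For $1\le k<N$, with $\psi$ the digamma function,
\[
\log\frac{\gamma_{N+k}}{\gamma_{N-k}(\kappa N)^{2\kappa k}}=\kappa\int_{-k}^k\big(\psi(\kappa(N+t)+1)-\log\kappa N\big)\,dt
=\kappa\int_0^k\log\Big(1-\frac{t^2}{N^2}\Big)dt+{\rm O}(k).
\]
The last integral is negative, and the factor $k$ of $a_m(N)$ is $1-k/N$ times the exponential of the left side. Thus $|a_m(N)|\le C^{m^2}$ for $m\le N$. If $m>\sqrt N$ then $N^{2L}\le m^{4L}$, and (\ref{est}) follows by bounding each term separately. This includes the case $m>N$.

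Let $m\le\sqrt N$. In Stirling's series for $\log\Gamma(z+a)$, the remainder after the term in $z^{1-2L}$ is ${\rm O}((1+|a|)^{2L+1}|z|^{-2L})$, uniformly for large $z$ with $\re z>0$ and $|a|\le|z|/2$. So truncating (\ref{stir}) to $p<L$ leaves an error ${\rm O}(m^{2L+2}N^{-2L})$. This error, and the retained terms, which are ${\rm O}(m^{2p+2}N^{-2p})$, are all bounded. Exponentiating, $a_m(N)$ differs from the truncation of $A(\Delta_m;1/N)$ by ${\rm O}(m^CN^{-2L})$.

By Proposition \ref{P5.1}, $\Phi_m(u;1/N)$ differs from its Taylor polynomial of degree $2L-1$ in $1/N$ by at most $C^{m^2}N^{-2L}$. Multiplying the two expansions, and using Propositions \ref{P3.2} and \ref{P4.4}, gives (\ref{est}).
\end{proof}

\subsection{Proof of Proposition \ref{P2.1}}
Part (a) is contained in Propositions \ref{P4.1} and \ref{P4.3}.

We first note that $Q_N$ is smooth for $x_1<\dots<x_r$, and that its derivatives are holomorphic in $\re\beta>0$. To see this, move all points in (\ref{Q}) by the flow of a smooth vector field on the circle which equals $1$ near $x_i$ and $0$ near the other $x_j$. This expresses $\partial Q_N/\partial x_i$ as an integral of the same form with an extra smooth factor, polynomial in $\beta$. The argument can be iterated.

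Let $\mathcal M$ be a fixed polynomial in the $\ell_k$, $k\ge-1$. Cauchy's estimates give $|\hat{\mathcal M}G|_{2R}\le C(1+m)^C|G|_{3R}$. For $\beta\in\mathcal C$, Proposition \ref{P3.3} gives $\mathcal MQ_N=\sum_{m\ge n}\Lambda_m[\hat{\mathcal M}G_{m,N}]$. The term $m=0$, if present, is independent of $N$, and in it $\hat U_l=0$ for $l\ge1$. The sum $\sum_mC^{m^2}m^{-\beta_1m^2/2}$ converges for every $C$. Hence (\ref{Lam}) and Proposition \ref{P5.2} give
\begin{equation}\label{onC}
\mathcal MQ_N=\sum_{l<L}N^{-2l}\,Q[\mathcal MU_l]+{\rm O}(N^{-2L}),\qquad Q[\mathcal M]:=\sum_{m\ge n}\Lambda_m[\hat{\mathcal M}G_{m,\infty}].
\end{equation}
The error is uniform in $\beta\in\mathcal C$ and in $r$, $x$, $\{\delta_i\}$, $\{\xi_i\}$. Since $n\le m$ in each term, it remains so after multiplying by $\pi^n$ to return to unit density.

Take $L=1$. Then $\mathcal MQ_N$ is a uniformly Cauchy sequence on $\mathcal C$. By continuity it is so on the whole boundary of $\mathcal R$, and by the maximum principle it is so on $\mathcal R$. The first order parts of $\ell_{-1},\dots,\ell_{r-2}$ have a nonvanishing Vandermonde determinant. So every partial derivative is a combination of such operators $\mathcal M$ with smooth coefficients. Thus for each $\beta\in\mathcal R$, $Q_N$ converges locally uniformly with all derivatives to a smooth function $Q_\infty$. Moreover $\mathcal MQ_\infty$ is continuous on $\mathcal R$, holomorphic inside, and equal to $Q[\mathcal M]$ on $\mathcal C$.

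It follows that $\mathcal M\big(Q_N-\sum_{l<L}N^{-2l}U_lQ_\infty\big)$ is continuous on $\mathcal R$ and holomorphic inside. By (\ref{onC}) it is ${\rm O}(N^{-2L})$ on the boundary. The maximum principle gives the same bound throughout $\mathcal R$, and in particular for real $\beta$. This proves (b) and (c).\qed

\appendix
\section*{Appendix A}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
We derive (\ref{av}) from the Kadell--Kaneko integral \cite{Ka97,Ka93}. The case we need states that for $a,\kappa>0$ and the normalised weight $W\propto\prod_j(w_j(1-w_j))^{a-1}V(w)^\beta$ on $[0,1]^M$,
\begin{equation}\label{kad}
\langle J_\lambda\rangle=J_\lambda(1^M)\frac{[a+(M-1)\kappa]_\lambda}{[2a+2(M-1)\kappa]_\lambda}.
\end{equation}
The operator $\mathcal J=W^{-1}\sum_j\partial_j\,w_j(1-w_j)W\,\partial_j$ preserves symmetric polynomials. It is triangular in the monomial basis, with diagonal entries $-\sum_i\lambda_i(\lambda_i-1+2a+\beta(M-i))$. By integration by parts, the linear functional defined by (\ref{kad}) annihilates the image of $\mathcal J$. This is an identity of rational functions of $a$.

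By analyticity it suffices to prove (\ref{av}) for real $\beta$. In the variables $w_j$, which lie on the line $\re w=\frac12$, the weight (\ref{wt}) is $W$ with $a=-\kappa(N-1)$. It decays like $|w_j|^{-m\beta-2}$ in each variable. So its average also annihilates $\mathcal JP$ whenever $P$ is symmetric of degree less than $\beta$.

For this $a$ the diagonal entries are $\sum_i\lambda_i(\beta(m+i-1)+1-\lambda_i)$, which are positive for $0<|\lambda|<\beta$. Hence, in degrees less than $\beta$, only one normalised functional annihilates the image of $\mathcal J$. It is given by (\ref{kad}), whose denominators do not vanish there. Since $a+(M-1)\kappa=-m\kappa$, this is (\ref{av}).

\section*{Appendix B}
\renewcommand{\thesection}{B}
\setcounter{equation}{0}
Equation (\ref{pde}) is a trigonometric form of Kaneko's system \cite{Ka93}. To verify it, rescale so that $S=\sin$. Let $\mathcal F$ be the integrand of (\ref{Psi}), and put $t_j=\cot(z_1-y_j)$. Then $\partial_1\mathcal F=\mathcal F\sum_jt_j$ and $\partial_1^2\mathcal F=\mathcal F(\sum_{j\ne k}t_jt_k-M)$. We use
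\begin{equation}\label{cot}
\cot(a-b)(\cot b-\cot a)=1+\cot a\cot b
\end{equation}
to compute
\begin{align*}
\sum_j\frac{\partial(t_j\mathcal F)}{\partial y_j}
&=\Big(M-\sum_{i\ge2}\sum_jt_j\cot(z_i-y_j)+\beta\sum_{j<k}(t_j-t_k)\cot(y_j-y_k)\Big)\mathcal F\\
&=\Big(Mq+\sum_{i\ge2}\cot(z_1-z_i)(\partial_1-\partial_i)+\kappa\partial_1^2+\kappa M^2\Big)\mathcal F .
\end{align*}
Each $t_j\mathcal F$ is smooth and periodic, so the left side integrates to zero. Since $Mq+\kappa M^2=\kappa(N^2-m^2)$, undoing the rescaling gives (\ref{pde}).

Now let $\Theta=\prod_{i<j}S(z_i-z_j)^{1/\beta}$ and $C_{ij}=h\cot(h(z_i-z_j))$, so that $\partial_i\log\Theta=\beta^{-1}\sum_{j\ne i}C_{ij}$. Then
\[
\Theta^{-1}B_h\Theta=\kappa\partial_1^2+\sum_{i\ge2}C_{1i}(\partial_1-\partial_i)+\kappa-\frac{h^2}{2\beta}+\frac E{2\beta},
\]
where
\[
E=\Big(\sum_{i\ge2}C_{1i}\Big)^2-2\sum_{i\ge2}C_{1i}\sum_{j\ne i}C_{ij}-3\sum_{i\ge2}(h^2+C_{1i}^2).
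\]
The squares $C_{1i}^2$ cancel, and by (\ref{cot}) each pair $2\le i<j$ contributes $-2h^2$. So $E=-(q^2-1)h^2$. With $q=\beta m$, the operator $\Theta^{-1}B_h\Theta$ is therefore the one in (\ref{pde}).

\end{document}
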